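\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Ends of Schreier graphs and Property FW\\ for groups of intermediate growth}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\syl}{\operatorname{syl}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Nr}{\mathsf{N}}
\newcommand{\nucl}{\mathcal{N}}
\newcommand{\lims}{\mathcal{J}}
\newcommand{\tile}{\mathcal{T}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite group of intermediate growth in which the Schreier graph of every subgroup has at
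most one end. In other words, the group has Property FW: all its actions on CAT(0) cube complexes have
bounded orbits. It is a torsion branch group generated by a finite automaton, and its limit space has no
local cut-points. More generally, every finitely generated group of subexponential growth embeds in a
finitely generated group of subexponential growth with Property FW. The same holds with amenability in
place of subexponential growth.
\end{abstract}

\tableofcontents

\section{Introduction}

Self-similar groups have been the main source of examples in the theory of growth since Grigorchuk
\cite{Gri} used them to answer Milnor's question on the existence of groups whose growth is neither
polynomial nor exponential. A self-similar group comes with an action on a rooted tree, and much of what is
known about its growth is read from the Schreier graphs of this action. If the group is contracting, these
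graphs approximate a compact fractal called its limit space \cite{Nek05}.

Every transitive action of a finitely generated group $G$ has a Schreier graph, and one of the first
invariants of this graph is its number of ends. By the work of Sageev, Gerasimov, and Niblo and Roller
\cite{Sag,Ger,NR}, the group $G$ has a Schreier graph with more than one end if and only if it acts on a
CAT(0) cube complex, possibly of infinite dimension, with unbounded orbits. If no such graph exists, $G$ is
said to have \emph{Property FW} (see the survey \cite{Cor}). Kazhdan groups have this property. Infinite
groups of polynomial growth never have it, because they virtually map onto $\Z$.

The familiar groups of intermediate growth behave in this respect like groups of polynomial growth. The
Grigorchuk groups and the simple groups of Nekrashevych \cite{Nek18} act on two-ended graphs, and the
permutational extensions of Bartholdi and Erschler \cite{BE12} map onto Grigorchuk groups. For groups
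generated by bounded automata, Bondarenko, D'Angeli and Nagnibeda \cite{BDN} determined the ends of all
Schreier graphs of the action on the boundary of the tree, and related them to cut-points of the limit
space. They found that the Fabrykowski--Gupta group and the iterated monodromy group of $z^2+i$, both of
intermediate growth, have uncountably many two-ended Schreier graphs, although almost all of their graphs
are one-ended. They also pointed out that one cannot stop at the boundary of the tree. All orbital graphs of
the Hanoi Towers group are one-ended, and yet another of its Schreier graphs has two ends.

Cornulier \cite{Cor} asked whether an infinite finitely generated amenable group can have Property FW. Such
a group was recently found by Matte Bon, Nekrashevych and Zheng \cite{MNZ26} in their study of
commensurating actions of self-similar groups. It is associated with the Sierpi\'nski carpet, and its
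amenability comes from random walks and conformal dimension \cite{MNZ25}, not from a bound on growth. To our
knowledge, no infinite group of subexponential growth with Property FW was known. There is a natural tension
between the two conditions. One proves subexponential growth by showing that a long word can carry only a few
points through the bottlenecks of a Schreier graph \cite{Nek18,BNZ}, and bottlenecks of bounded width are
what produce ends.

The main goal of this paper is to show that the two conditions are compatible, and that requiring Property
FW puts no restriction on the subgroups of a group of subexponential growth. The point is that the width of
a bottleneck and the rate at which words move points through it can be controlled separately. Our groups act
on trees with two kinds of levels. A \emph{wide} level doubles the size of every cut in every Schreier
graph, and at most doubles the rate. A \emph{narrow} level does not decrease the size of cuts, and multiplies
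the rate by at most $10/11$. A suitable mixture sends the size of cuts to infinity and the rate to zero.

\subsection*{Plan of the paper and main results}

We prove the following.

\begin{itemize}
\item There is an infinite finitely generated torsion group with Property FW whose growth is at most
$\exp(Cn^{\alpha})$ for some $\alpha<1$. It is a contracting self-similar branch group
(Theorem~\ref{thm_example}).

\item Every countable group whose finitely generated subgroups have subexponential growth embeds in a
finitely generated group of subexponential growth with Property FW (Theorem~\ref{thm_embedding}).

\item Every finitely generated amenable group embeds in a finitely generated amenable group with Property FW
(Theorem~\ref{thm_amenable}).

\item The limit space of the group in the first item has no local cut-points (Theorem~\ref{thm_cutpoints}).
\end{itemize}

Section~\ref{sec_prelim} fixes the terminology. In Section~\ref{sec_groups} we define the groups and show
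that each of them is the wreath product of the next one with a finite group. In Section~\ref{sec_ends} we
prove that they have Property FW whenever there are infinitely many wide levels (Theorem~\ref{thm_FW}). The
proof is a descent on the size of a cut, and it covers the Schreier graphs of all subgroups. Growth is
estimated in Section~\ref{sec_growth}, and limit spaces are considered in Section~\ref{sec_cut}.
Section~\ref{sec_examples} contains examples.

Several ingredients are borrowed. Bounding growth by the total length of sections is the method of
\cite{Gri,Bar}, and counting passages through a part of a Schreier graph comes from \cite{BNZ}. Covering a
finite group by proper subgroups in order to force cancellation is the mechanism behind the Grigorchuk
group, spinal groups \cite{BS} and the groups of \cite{Nek18}. The use of perfect groups to obtain a full
wreath product goes back to P.~Neumann \cite{Neu}, and attaching a given group along rays of the tree is
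modelled on \cite{BE12,BE14}. The idea of reaching Property FW through a self-similar group with a
well-connected limit space is due to \cite{MNZ26}. Actions of branch groups on trees and cube complexes were
studied earlier in \cite{DG}. We give our own proof of Property FW, since the groups in the embedding
theorems need not be contracting, or even residually finite.

\section{Preliminaries}\label{sec_prelim}

This section recalls the notions used below. We refer to \cite{Cor} for Property FW and to \cite{Nek05} for
self-similar groups. All actions are on the left.

\subsection{Schreier graphs and their ends}

Let a group $G$ with a finite generating set act transitively on a set $Y$. The \emph{Schreier graph} of the
action has vertex set $Y$ and an edge from $y$ to $sy$ for every $y\in Y$ and every generator $s$. A
\emph{boundary edge} of a subset $M\subset Y$ is an edge with exactly one endpoint in $M$. The set $M$ has
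finitely many boundary edges if and only if it is \emph{commensurated}, that is, $gM\sd M$ is finite for all
$g\in G$.

\begin{defi}
A subset $M\subset Y$ is \emph{splitting} if it is commensurated and both $M$ and $Y\setminus M$ are
infinite.
\end{defi}

The Schreier graph has more than one end exactly when $Y$ has a splitting subset. Thus $G$ has Property FW
if and only if no transitive $G$-set has a splitting subset. We use the property only in this form.

\subsection{Wreath products and self-similar groups}

Let $G'$ be a group of permutations of a set $\Xi$, let $X$ be a finite set, and let $Q\le\Sym(X)$. The
\emph{wreath product} $G'\wr Q$ consists of the permutations of $X\times\Xi$ of the form
\[
g(x,\zeta)=(g(x),\,g|_x\zeta),
\]
where $x\mapsto g(x)$ belongs to $Q$ and the \emph{sections} $g|_x$ belong to $G'$. We have
$(gh)|_x=g|_{h(x)}\,h|_x$. For $r\in G'$ we write $r_{[x]}$ for the element that acts trivially on $X$, has
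section $r$ at $x$, and has trivial sections elsewhere. Then
\begin{equation}\label{eq_conj}
g\,r_{[x]}\,g^{-1}=\bigl(g|_x\, r\, (g|_x)^{-1}\bigr)_{[g(x)]}.
\end{equation}
The subgroups $G'_{[x]}$ generate the \emph{base group} $(G')^X$.

A group $G$ of permutations of $X^{\omega}=X\times X^{\omega}$ is \emph{self-similar} if
$G\le G\wr\Sym(X)$. Iterating, we get an action on every $X^n$ and sections $g|_v$ for $v\in X^n$. The group
is \emph{contracting} if there is a finite set $\nucl\subset G$ such that, for each $g\in G$, we have
$g|_v\in\nucl$ for all sufficiently long words $v$. The smallest such set is the \emph{nucleus}. If
$G=G\wr Q$ with $Q$ transitive on $X$, then $G$ is transitive on every $X^n$, and it is a self-replicating
regular branch group.

\subsection{Growth}

Let $\ell$ be the word length on a finitely generated group $G$, and let $\gamma_G(n)$ be the number of
elements with $\ell(g)\le n$. The growth is \emph{subexponential} if $\frac1n\log\gamma_G(n)\to0$. It is
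\emph{intermediate} if in addition $\gamma_G$ is not bounded by a polynomial. The following estimate is
standard (compare \cite{Gri,Bar}).

\begin{lemma}\label{lem_growth}
Let $G\le G\wr\Sym(X)$ be finitely generated and put $d=|X|$. Suppose that
$\sum_{x\in X}\ell(g|_x)\le\theta\,\ell(g)+C$ for all $g\in G$, where $0<\theta<1$. If
$\frac{\log d}{\log(d/\theta)}<\alpha<1$, then $\gamma_G(n)\le\exp(Kn^{\alpha})$ for some $K$ and all $n$.
\end{lemma}
\begin{proof}
Choose $\theta'\in(\theta,1)$ with $d^{1-\alpha}\theta'^{\alpha}=1-\delta$, $\delta>0$. Choose $n_0$ such
that $\theta n+C\le\theta'n$ and $d!\,(n+1)^d\le\exp(\delta n^{\alpha})$ for $n\ge n_0$. Choose $K\ge1$ such
that the bound holds for $n<n_0$.

For $n\ge n_0$, an element of length at most $n$ is determined by its action on $X$ and by its sections.
Their lengths $n_x$ have sum at most $\theta'n<n$, so $\sum_xn_x^{\alpha}\le(1-\delta)n^{\alpha}$ by
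concavity. By induction,
\[
\gamma_G(n)\le d!\,(n+1)^d\exp\bigl(K(1-\delta)n^{\alpha}\bigr)\le\exp(Kn^{\alpha}).\qedhere
\]
\end{proof}

\section{Groups defined by sequences of patterns}\label{sec_groups}

In this section we introduce the groups studied in the paper and describe their algebraic structure.

\subsection{Standing notation}

Put $S=\Alt(5)$. Let $A=A_1\times A_2$ and $B=B_1\times B_2$ be two copies of $S\times S$. Let $H$ be a
finitely generated perfect group, possibly trivial, with a finite symmetric generating set $T$, and put
$\hB=B\times H$. Elements of $A$ have \emph{type $A$}, and elements of $\hB$ have \emph{type $B$}. We denote
by $\tau$ the automorphism of $A$, and also of $\hB$, that exchanges the two factors $S$ and is the identity
on $H$.

Let $K_1,\dots,K_{11}$ be the five point stabilizers of $S$ in its natural action and the six point
stabilizers in its action as $\mathrm{PSL}_2(5)$ on the projective line. An element of order $1$, $2$ or $3$
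fixes a point in the first action, and an element of order $5$ fixes a point in the second. Hence
\begin{equation}\label{eq_cover}
S=K_1\cup\dots\cup K_{11}.
\end{equation}

\subsection{The wide and the narrow pattern}

\begin{defi}
A \emph{pattern} is a finite set $X$ with actions of $A$ and $\hB$, in which $A_2$, $B_2$ and $H$ act
trivially, together with a set of \emph{$A$-ports}, each fixed by $A$, and a set of \emph{$B$-ports}, each
fixed by $\hB$. Orbits of $A$ and of $\hB$ with more than one point are called \emph{$A$-blocks} and
\emph{$B$-blocks}.

A \emph{track} is a sequence of distinct points $x_0,x_1,\dots,x_k$ from a $B$-port to an $A$-port in which
consecutive pairs lie alternately in an $A$-block and in a $B$-block, starting with an $A$-block and ending
with a $B$-block.
\end{defi}

We need only two patterns.

\medskip\noindent\textbf{The wide pattern $\W$.} This is the set $\{1,\dots,8\}$. The group $A_1$ acts
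naturally on $\{1,2,3,4,5\}$ and fixes the other points. The group $B_1$ acts naturally on $\{4,5,6,7,8\}$
and fixes the other points. The $B$-ports are $1$ and $2$, and the $A$-ports are $7$ and $8$. There are two
disjoint tracks, namely $1,4,7$ and $2,5,8$.

\medskip\noindent\textbf{The narrow pattern $\Nr$.} This is the union of a row of blocks
\[
U_1,\ V_1,\ U_2,\ V_2,\ \dots,\ U_{11},\ V_{11}.
\]
Each $U_j$ is an $A$-block of five points with the natural action of $A_1$. Each $V_j$ is a $B$-block
isomorphic to $S/K_j$, and $z_j\in V_j$ denotes the point with stabilizer $K_j$. Neighbouring blocks share
exactly one point, and all other pairs of blocks are disjoint. More precisely,
\[
U_j\cap V_j=\{y_j\}\ \text{ with } y_j\ne z_j,\qquad V_j\cap U_{j+1}=\{z_j\}\ \text{ with }z_j\ne y_{j+1}.
\]
The only $B$-port is a point $z_0\in U_1\setminus\{y_1\}$, and the only $A$-port is $z_{11}$. The sequence
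$z_0,y_1,z_1,\dots,y_{11},z_{11}$ is a track. The pattern has $55+61-21=95$ points.

\medskip
Put $p(\W)=2$ and $p(\Nr)=1$. Each of the two patterns $X$ has $p(X)$ ports of either type and $p(X)$
pairwise disjoint tracks, and any two of its points are joined by a chain of blocks.

\subsection{The groups}

Fix a sequence $X_0,X_1,X_2,\dots$ with $X_i\in\{\W,\Nr\}$, and put
\[
\Omega_i=X_i\times X_{i+1}\times\cdots,\qquad \Xi_i=\Omega_i\times H.
\]
An element $s\in A\cup\hB$ acts on a point $(x_ix_{i+1}\dots,\,k)\in\Xi_i$ as follows.
\begin{itemize}
\item If $j$ is the first index such that $x_j$ is not a port of the type of $s$, then $s$ replaces $x_j$ by
$\tau^{j-i}(s)(x_j)$ and changes nothing else.
\item If there is no such index, then $s\in A$ fixes the point, while $s=(b,h)\in\hB$ replaces $k$ by $hk$.
\end{itemize}
This defines actions of $A$ and $\hB$ on $\Xi_i$, and the action of $H$ is faithful.

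\begin{defi}
The group $G_i=G_i(H)$ is the group of permutations of $\Xi_i$ generated by $A$ and $\hB$.
\end{defi}

The group $G_i$ is generated by the finite set $A\cup B\cup T$, and it contains $H$. It is perfect, because
it is generated by perfect subgroups. Since $\Xi_i=X_i\times\Xi_{i+1}$, we have
$G_i\le G_{i+1}\wr\Sym(X_i)$, where
\begin{equation}\label{eq_recursion}
s|_x=\begin{cases}\tau(s)&\text{if $x$ is a port of the type of $s$,}\\ 1&\text{otherwise,}\end{cases}
\qquad s\in A\cup\hB,\ x\in X_i.
\end{equation}
In particular, \emph{if $s\in A\cup\hB$ moves $x$, then $s|_x=1$}. Let $Q_i$ be the transitive permutation
group that $G_i$ induces on $X_i$.

\begin{prop}\label{prop_wreath}
We have $G_i=G_{i+1}\wr Q_i$ for every $i$.
\end{prop}
\begin{proof}
We must show that $G_i$ contains the base group. Let $L_i$ be the normal closure of $A_1\cup B_1\cup H$ in
$G_i$. It is generated by perfect subgroups, so it is perfect. Write $X=X_i$.

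\emph{Step 1: $(L_{i+1})^X\le G_i$.} For $x\in X$ let $R_x=\{r\in G_{i+1}: r_{[x]}\in G_i\}$. Two points of
one block are related by a generator with trivial section, so \eqref{eq_conj} shows that $R_x=R$ does not
depend on $x$. Applying \eqref{eq_conj} at the ports, we see that $R$ is normalized by $A$ and $\hB$. Hence
it is normal in $G_{i+1}$, and it is enough to check that $R$ contains $A_1$ and $B_1\times H$.

An element $u$ of $A_2$ or of $B_2\times H$ acts trivially on $X$. It has section $\tau(u)$ at the ports of
its type and trivial sections elsewhere. This settles the case $X=\Nr$, where there is one port of each type.

Let $X=\W$, and choose $a\in A_1$ with $a(1)=1$ and $a(2)=3$. For $u,u'\in B_2\times H$, the element $u$ can
have nontrivial sections only at $1$ and $2$, and $au'a^{-1}$ only at $1$ and $3$. Therefore
\[
[u,\,au'a^{-1}]=[\tau(u),\tau(u')]_{[1]}.
\]
As $B_1\times H$ is perfect, it lies in $R$. The same argument, using an element of $B_1$ that fixes $8$ and
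sends $7$ to $6$, gives $A_1\le R$.

\emph{Step 2: $L_i=G_i$.} Choose $a\in A_1$ and $x\in X$ with $a(x)=y\ne x$, and let $r,r'\in L_{i+1}$. By
Step~1, the elements $r_{[x]}$ and $r'_{[x]}$ belong to $G_i$. So the normal subgroup $L_i$ contains
\[
c=a\,r_{[x]}\,a^{-1}\,r_{[x]}^{-1}=r_{[y]}\,(r^{-1})_{[x]}
\qquad\text{and}\qquad [c,r'_{[x]}]=[r^{-1},r']_{[x]}.
\]
Since $L_{i+1}$ is perfect, $L_i$ contains $(L_{i+1})_{[x]}$. By conjugation it contains $(L_{i+1})^X$. The
groups $A_2$ and $B_2$ lie in $(L_{i+1})^X$ by \eqref{eq_recursion}. Hence $L_i=G_i$.

Step~2 holds for every index. Thus $L_{i+1}=G_{i+1}$, and Step~1 completes the proof.
\end{proof}

Iterating, we see that for $j>i$ the group $G_i$ is the wreath product of $G_j$ with a transitive
permutation group of $X_i\times\dots\times X_{j-1}$. In particular $G_i$ is infinite.

\begin{cor}\label{cor_noZ}
No finite index subgroup of $G_i$ has a nontrivial homomorphism to $\Z$.
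\end{cor}
\begin{proof}
Otherwise some normal subgroup of finite index has infinite abelianization. Then $G_i$ has an infinite
quotient $\overline G$ with an abelian normal subgroup $E$ of finite index $m$. Choose $j$ such that the base
group of $G_i$ at level $j$ is a product of more than $2^m$ copies of $G_j$. These copies are perfect,
conjugate to each other, and pairwise commuting.

The base group has finite index, so all the copies have nontrivial images in $\overline G$. A nontrivial
perfect group cannot lie in $E$, so their images in $\overline G/E$ are nontrivial and perfect as well.
These images are non-abelian and commute with one another, so they are pairwise distinct. But a group of
order $m$ has at most $2^m$ subgroups.
\end{proof}

\section{Ends of Schreier graphs}\label{sec_ends}

In this section we prove Property FW. We first show that a transitive $G_i$-set with a splitting subset is,
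up to finite fibres, induced from a $G_{i+1}$-set. We then compare the sizes of cuts in the two sets along
the tracks of the pattern $X_i$.

\subsection{Splitting sets and direct products}

The next lemma is a form of the familiar fact that a product of two infinite graphs has one end.

\begin{lemma}\label{lem_product}
Let $\Gamma_1$ and $\Gamma_2$ be finitely generated groups, and suppose that no finite index subgroup of
$\Gamma_2$ has a nontrivial homomorphism to $\Z$. Let $\Gamma_1\times\Gamma_2$ act transitively on a set $O$
with a splitting subset $M$. Then $\Gamma_1$ or $\Gamma_2$ has finite orbits on $O$.
\end{lemma}
\begin{proof}
Each factor permutes the orbits of the other transitively, so all orbits of one factor have the same
cardinality. Suppose that both factors have infinite orbits.

A $\Gamma_1$-orbit that meets both $M$ and $O\setminus M$ contains a boundary edge of $M$ for the generators
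of $\Gamma_1$. So there are only finitely many such orbits. Since $\Gamma_2$ commensurates $M$, the
intersections of $M$ with the $\Gamma_1$-orbits are all finite or all infinite. If they were all finite,
every orbit meeting $M$ would also meet $O\setminus M$, and $M$ would be finite. Hence they are all
infinite, and the same holds for $O\setminus M$. It follows that there are finitely many $\Gamma_1$-orbits.

Let $\Omega$ be one of them and put $N=M\cap\Omega$. The stabilizer $\Lambda$ of $\Omega$ in $\Gamma_2$ has
finite index, so its orbits are infinite. It commensurates $N$, and it acts by automorphisms on the Schreier
graph of $\Gamma_1$ on $\Omega$. This graph is connected and locally finite. Let $D$ be a finite connected
set of vertices that contains both endpoints of every boundary edge of $N$. Choose $c\in\Lambda$ with
$cD\cap D=\emptyset$.

The connected set $cD$ contains no boundary edge of $N$. So it is disjoint from one of the sets $N$ and
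$\Omega\setminus N$, which we call $N'$. Likewise $D$ is disjoint from one of the sets $cN$ and
$\Omega\setminus cN$, which we call $N''$. A boundary edge of $N'\cap N''$ would have both endpoints in $D$
or both in $cD$, while $N'\cap N''$ meets neither of these sets. So $N'\cap N''$ has no boundary edges, and
by connectedness it is empty.

The set $cN\sd N$ is finite, so $N\cap cN$ and $\Omega\setminus(N\cup cN)$ are both infinite. Therefore the
empty intersection is $N\setminus cN$ or $cN\setminus N$. Also $cN\ne N$, since these sets have different
boundary edges. Hence the homomorphism
\[
\Lambda\to\Z,\qquad g\mapsto|gN\setminus N|-|N\setminus gN|,
\]
does not vanish on $c$. This contradicts the hypothesis.
\end{proof}

If $Z$ is a $G_{i+1}$-set, then $G_i$ acts on $X_i\times Z$ by $g(x,z)=(g(x),g|_xz)$. For a subset
$N\subset X_i\times Z$ we write $N(x)=\{z:(x,z)\in N\}$.

\begin{prop}\label{prop_induced}
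Let $Y$ be a transitive $G_i$-set with a splitting subset $M$. Then there are a transitive $G_{i+1}$-set $Z$
and a $G_i$-equivariant surjection $\pi:Y\to X_i\times Z$ with finite fibres, having the following property.
If
\[
\overline M=\{u\in X_i\times Z:\ \pi^{-1}(u)\subset M\},
\]
then for every $x\in X_i$ both $\overline M(x)$ and $Z\setminus\overline M(x)$ are infinite.
\end{prop}
\begin{proof}
Write $G=G_i$, $G'=G_{i+1}$ and $X=X_i$. By Proposition~\ref{prop_wreath}, the base group $D=(G')^X$ is a
normal subgroup of finite index in $G$. It has finitely many orbits on $Y$, and $G$ permutes them
transitively. Since $M$ is commensurated by $G$, both $M$ and its complement meet every $D$-orbit $O$ in an
infinite set. So $M\cap O$ is a splitting subset of $O$.

As $O$ is infinite, some factor $G'_{[x]}$ has infinite orbits on $O$. By Lemma~\ref{lem_product} and
Corollary~\ref{cor_noZ}, the product $D_x$ of the remaining factors has finite orbits on $O$. In particular
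the point $x=x(O)$ is unique, and \eqref{eq_conj} gives $x(gO)=g(x(O))$. Let $Y_x$ be the union of the orbits
$O$ with $x(O)=x$. Then $Y$ is the disjoint union of the sets $Y_x$, and $gY_x=Y_{g(x)}$.

The stabilizer of $x$ in $G$ is transitive on $Y_x$. It equals $G'_{[x]}\times E_x$, where
\[
E_x=\{g\in G:\ g(x)=x,\ g|_x=1\}.
\]
The group $E_x$ contains $D_x$ as a subgroup of finite index. Hence it is finitely generated and has finite
orbits on $Y_x$.

Fix $o\in X$, and let $Z$ be the set of $E_o$-orbits in $Y_o$. It is a transitive $G'$-set, with $r\in G'$
acting as $r_{[o]}$. For each $x$ choose $q_x\in G$ with $q_x(x)=o$ and $q_x|_x=1$. Define
\[
\pi(y)=(x,\,E_o\,q_x\,y)\qquad\text{for }y\in Y_x.
\]
For $g\in G$, the element $q_{g(x)}\,g\,q_x^{-1}$ fixes $o$ and has section $g|_x$ there. So it belongs to
$(g|_x)_{[o]}E_o$, and therefore $\pi$ is equivariant. Since $q_x^{-1}E_oq_x=E_x$, the fibres of $\pi$ over
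$\{x\}\times Z$ are the $E_x$-orbits in $Y_x$.

Finally, $E_x$ is finitely generated and commensurates $M\cap Y_x$. So only finitely many of these fibres
meet both $M$ and its complement. The fibres are finite, while $M\cap Y_x$ and $Y_x\setminus M$ are infinite.
Hence infinitely many fibres lie in $M$, and infinitely many are disjoint from $M$.
\end{proof}

\subsection{Cuts and their sizes}

Counting boundary edges would lose a constant factor at each level. The following way of measuring a
splitting set loses nothing.

\begin{defi}
A \emph{cut} for $G_i$ is a triple $(Y,M_A,M_B)$, where $Y$ is a transitive $G_i$-set, $M_A\subset Y$ is
$A$-invariant, $M_B\subset Y$ is $B$-invariant, both $M_B$ and $Y\setminus M_B$ are infinite, and the number
\[
|M_A\sd M_B|+\sum_{h\in T}|hM_B\sd M_B|
\]
is finite. This number is the \emph{size} of the cut. We let $e_i$ be the smallest size of a cut for $G_i$,
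with $e_i=\infty$ if there are no cuts.
\end{defi}

\begin{lemma}\label{lem_cuts}
We have $e_i\ge1$. If $(Y,M_A,M_B)$ is a cut, then $M_B$ is splitting. The group $G_i$ has Property FW if and
only if $e_i=\infty$.
\end{lemma}
\begin{proof}
In a cut of size zero, $M_A=M_B$ would be a nonempty proper $G_i$-invariant subset of $Y$, which is
impossible. In any cut, $M_B$ is commensurated by $B$ and by $H$. It is also commensurated by $A$, because it
differs from $M_A$ by a finite set. So $M_B$ is splitting.

Conversely, let $M\subset Y$ be splitting. The groups $A$ and $B$ are finite, so the sets
$M_A=\bigcup_{a\in A}aM$ and $M_B=\bigcup_{b\in B}bM$ differ from $M$ by finite sets. They form a cut.
\end{proof}

\begin{prop}\label{prop_descent}
We have $e_i\ge p(X_i)\,e_{i+1}$ for every $i$.
\end{prop}
\begin{proof}
We may assume that $e_i<\infty$. Let $(Y,M_A,M_B)$ be a cut of size $e_i$, and apply
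Proposition~\ref{prop_induced} to $M_B$. For any $N\subset Y$, let $\overline N$ be the set of points of
$X_i\times Z$ whose whole fibre lies in $N$. The operation $N\mapsto\overline N$ commutes with the action of
$G_i$. Also $|\overline N\sd\overline{N'}|\le|N\sd N'|$, because the fibre over a point of
$\overline N\sd\overline{N'}$ meets $N\sd N'$.

Thus $\overline{M_A}$ is $A$-invariant and $\overline{M_B}$ is $B$-invariant. The group $H$ acts trivially on
$X_i$, and its only nontrivial sections are at the $B$-ports. Hence
\begin{equation}\label{eq_slices}
\sum_{x\in X_i}\bigl|\overline{M_A}(x)\sd\overline{M_B}(x)\bigr|
+\sum_{x\text{ a $B$-port}}\ \sum_{h\in T}\bigl|h\overline{M_B}(x)\sd\overline{M_B}(x)\bigr|\ \le\ e_i.
\end{equation}
By \eqref{eq_recursion}, invariance has the following consequences.
\begin{itemize}
\item The set $\overline{M_A}(x)$ is the same for all $x$ in one $A$-block, and $\overline{M_B}(x)$ is the
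same for all $x$ in one $B$-block.
\item If $x$ is an $A$-port, then $\overline{M_A}(x)$ is an $A$-invariant subset of $Z$. If $x$ is a
$B$-port, then $\overline{M_B}(x)$ is a $B$-invariant subset of $Z$.
\end{itemize}

Let $x_0,\dots,x_k$ be a track. Put $N_B=\overline{M_B}(x_0)$ and $N_A=\overline{M_A}(x_k)$, and consider the
sequence of subsets of $Z$
\[
N_B,\quad \overline{M_A}(x_0)=\overline{M_A}(x_1),\quad \overline{M_B}(x_1)=\overline{M_B}(x_2),\quad\dots,\quad
\overline{M_B}(x_{k-1})=\overline{M_B}(x_k),\quad N_A.
\]
The triangle inequality gives
\[
|N_A\sd N_B|\le\sum_{j=0}^k\bigl|\overline{M_A}(x_j)\sd\overline{M_B}(x_j)\bigr|.
\]
Both $N_B$ and $Z\setminus N_B$ are infinite by Proposition~\ref{prop_induced}. So $(Z,N_A,N_B)$ is a cut for
$G_{i+1}$, and its size is at most the sum of those terms of \eqref{eq_slices} that are indexed by the points
of the track. These terms therefore add up to at least $e_{i+1}$. It remains to recall that $X_i$ contains
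$p(X_i)$ pairwise disjoint tracks.
\end{proof}

\begin{theor}\label{thm_FW}
Let $H$ be a finitely generated perfect group. If the sequence $X_0,X_1,\dots$ contains infinitely many wide
patterns, then $G_0(H)$ has Property FW.
\end{theor}
\begin{proof}
If there are $k$ wide patterns among $X_0,\dots,X_{j-1}$, then $e_0\ge2^ke_j\ge2^k$ by
Proposition~\ref{prop_descent} and Lemma~\ref{lem_cuts}. Hence $e_0=\infty$.
\end{proof}

\section{Growth}\label{sec_growth}

We now estimate growth. A single inequality on the sections of a word gives both the self-similar example
and the embedding theorem.

\subsection{Counting syllables}

Let $F$ be the free product $A*\hB$. It maps onto each $G_i$. For $w\in F$, let $\syl(w)$ be the number of
syllables in the normal form of $w$. Let $\len(w)$ be the sum of the word lengths, with respect to $T$, of the
$H$-components of these syllables. Both functions are subadditive.

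For a pattern $X$, formula \eqref{eq_recursion} defines a homomorphism $F\to F\wr\Sym(X)$. So elements of $F$
have sections in $F$, and these are compatible with the sections in the groups $G_i$. Put $\eta=10/11$.

\begin{lemma}\label{lem_syllables}
For every $w\in F$ we have
\begin{align*}
\sum_{x\in\W}\syl(w|_x)&\le2\syl(w), & \sum_{x\in\W}\len(w|_x)&\le2\len(w),\\
\sum_{x\in\Nr}\syl(w|_x)&\le\eta\,\syl(w)+191, & \sum_{x\in\Nr}\len(w|_x)&\le\len(w).
\end{align*}
\end{lemma}
\begin{proof}
Let $w=s_n\cdots s_1$ be the normal form. Place a token on every point of the pattern $X$, and move the
tokens by $s_1,\dots,s_n$ in this order. A token \emph{collects} $\tau(s_t)$ at step $t$ if it stands on a
port of the type of $s_t$. Then $w|_x$ is the product of the elements collected by the token that started at
$x$. Exactly $p(X)$ tokens collect an element at each step. This proves all the inequalities except the one
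for $\syl$ on $\Nr$.

Let $X=\Nr$. Call a \emph{passage} a pair of steps at which one token collects first an element of type $B$
and then an element of type $A$, with nothing collected in between. Suppose that the token starting at $x$
makes $c_x$ passages. The elements it collects form at most $2c_x+2$ runs of constant type, so
$\syl(w|_x)\le2c_x+2$.

Fix $j\in\{1,\dots,11\}$. During a passage the token travels from $z_0$ to $z_{11}$. Since the blocks form a
row, it must visit $z_j$, and on its first visit it arrives from another point of $V_j$. This happens at a
step $t$ for which $s_t$ has type $B$ and moves $z_j$. Equivalently, the $B_1$-component of $s_t$ is not in
$K_j$. Let $n_j$ be the number of steps with this property.

Only one token arrives at $z_j$ at a given step, and the passages of one token occupy disjoint time
intervals. So different passages give different steps $t$, and $\sum_xc_x\le n_j$ for every $j$.

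There are at most $(n+1)/2$ syllables of type $B$. By \eqref{eq_cover}, each of them is counted in at most
ten of the eleven numbers $n_j$. Averaging over $j$ gives $\sum_xc_x\le\eta(n+1)/2$. Therefore
\[
\sum_x\syl(w|_x)\le\eta(n+1)+2\cdot95\le\eta n+191.\qedhere
\]
\end{proof}

Applying the lemma level by level, we get the following.

\begin{cor}\label{cor_levels}
Suppose that $X_0,\dots,X_{j-1}$ consist of $k$ wide and $m$ narrow patterns. Then there is a constant $C$
such that, for all $w\in F$,
\[
\sum_v\syl(w|_v)\le2^k\eta^m\syl(w)+C,\qquad\sum_v\len(w|_v)\le2^k\len(w),
\]
where $v$ runs over $X_0\times\dots\times X_{j-1}$.
\end{cor}

\subsection{A self-similar group of intermediate growth}

Fix $m\ge8$, so that $\theta=2\eta^m<1$. Consider the periodic sequence in which one wide pattern is
followed by $m$ narrow ones, and take $H=1$. Put $X=\W\times\Nr^m$. Then $\Omega_0=X^{\omega}$ and
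$G_{m+1}=G_0$. We denote this group by $\mathcal G_m$.

\begin{theor}\label{thm_example}
For every $m\ge8$, the group $\mathcal G_m$ is an infinite torsion group of intermediate growth with Property
FW. It is a contracting self-similar branch group generated by a finite automaton, and
\[
\gamma_{\mathcal G_m}(n)\le\exp(Kn^{\alpha})\qquad\text{for some $K>0$ and $\alpha<1$.}
\]
\end{theor}
\begin{proof}
Write $G=\mathcal G_m$. Property FW is Theorem~\ref{thm_FW}. By Proposition~\ref{prop_wreath} we have
$G=G\wr Q$ with $Q$ transitive on $X$, so $G$ is an infinite self-similar branch group. The finite generating
set $A\cup B$ is closed under taking sections, so it is the state set of a finite automaton.

The word length $\ell(g)$ with respect to $A\cup B$ is the least value of $\syl(w)$ over the preimages
$w\in F$ of $g$. So Corollary~\ref{cor_levels} gives
\[
\sum_{x\in X}\ell(g|_x)\le\theta\,\ell(g)+C.
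\]
The bound on growth follows from Lemma~\ref{lem_growth}. The same inequality shows that all sufficiently deep
sections of $g$ have length at most $C/(1-\theta)+1$. Hence $G$ is contracting.

To prove that $G$ is torsion, put $\kappa(w)=\lim_n\syl(w^n)/n$ for $w\in F$. This number is zero if $w$ is
conjugate into $A$ or $B$. Otherwise it is the number of syllables in a cyclically reduced conjugate of $w$.
We show by induction on the integer $\kappa(w)$ that the image of $w$ in $G$ has finite order. This is clear
if $\kappa(w)=0$.

Let $\kappa(w)>0$. If $x$ lies in a cycle of length $L$ of the action of $w$ on $X$, put $w_x=w^L|_x$. Then
$w^{Ln}|_x=w_x^n$, and the $L$ elements $w_x$ belonging to one cycle are conjugate in $F$. Apply
Corollary~\ref{cor_levels} to $w^{Ln}$, divide by $n$, and let $n\to\infty$. We get
$L\kappa(w_x)\le\theta L\kappa(w)$, so $\kappa(w_x)<\kappa(w)$. By induction, every $w_x$ has finite order in
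$G$. A suitable power of $w$ acts trivially on $X$, and its sections are powers of the $w_x$. Hence $w$ has
finite order in $G$.

An infinite finitely generated torsion group is not virtually nilpotent. By Gromov's theorem \cite{Gro}, the
growth of $G$ is not polynomial.
\end{proof}

\subsection{Embedding theorems}

The construction requires $H$ to be perfect. We first check that this is no restriction.

\begin{lemma}\label{lem_perfect}
Every finitely generated group $\Gamma$ embeds in a finitely generated perfect subgroup of
$\Gamma\wr\Alt(d)$ for some $d\ge5$.
\end{lemma}
\begin{proof}
Write $\Gamma/[\Gamma,\Gamma]=\Z^r\oplus E$ with $E$ finite. Let $\varphi_1,\dots,\varphi_r:\Gamma\to\Z$ be
the coordinates in $\Z^r$, and let $t_1,\dots,t_r\in\Gamma$ map to the standard basis of $\Z^r$. The map
\[
g\mapsto\bigl(g,\ t_1^{-\varphi_1(g)},\dots,t_r^{-\varphi_r(g)}\bigr)
\]
is an injective homomorphism, and the image of the product of its coordinates in $\Gamma/[\Gamma,\Gamma]$
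lies in $E$. Repeating this tuple $5|E|$ times, we embed $\Gamma$ in
\[
P=\{(g_1,\dots,g_d)\in\Gamma^d:\ g_1\cdots g_d\in[\Gamma,\Gamma]\},\qquad d=5|E|(r+1).
\]
We show that $P\rtimes\Alt(d)$ is finitely generated and perfect.

For $s$ in a finite generating set of $\Gamma$ and $i\ne j$, let $u_{ij}(s)\in P$ have $s$ in position $i$,
$s^{-1}$ in position $j$, and $1$ elsewhere. The subgroup $P_0$ generated by these elements projects onto
each coordinate. It contains $[u_{12}(s),u_{13}(s')]=([s,s'],1,\dots,1)$, and hence it contains
$[\Gamma,\Gamma]$ in the first coordinate. By symmetry it contains $[\Gamma,\Gamma]^d$. The elements
$u_{ij}(s)$ generate $P$ modulo this subgroup, so $P_0=P$.

Finally, for distinct $i,j,k$ we have $u_{ij}(s)=u_{ik}(s)\,u_{jk}(s)^{-1}$, and $u_{ik}(s)$ is conjugate to
$u_{jk}(s)$ by an element of $\Alt(d)$. So every $u_{ij}(s)$ is a commutator. The group $\Alt(d)$ is perfect,
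and the lemma follows.
\end{proof}

\begin{theor}\label{thm_embedding}
Let $\Gamma$ be a countable group all of whose finitely generated subgroups have subexponential growth. Then
$\Gamma$ embeds in a finitely generated group of subexponential growth with Property FW.
\end{theor}
\begin{proof}
Bartholdi and Erschler \cite{BE14} proved that such a group embeds in a finitely generated group of
subexponential growth. So we may assume that $\Gamma$ is finitely generated. Then $\Gamma\wr\Alt(d)$ has
subexponential growth. By Lemma~\ref{lem_perfect}, $\Gamma$ embeds in a finitely generated perfect group $H$
of subexponential growth. In view of Theorem~\ref{thm_FW}, it is enough to find a sequence with infinitely
many wide patterns for which $G_0=G_0(H)$ has subexponential growth.

For $0<t<1$ put
\[
\Phi(t)=\sum_{s\in A\cup\hB}t^{\len(s)}.
\]
This sum is finite because $H$ has subexponential growth, and $\Phi(t)\ge1$. The number of sequences of $u$
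elements of $A\cup\hB$ whose values of $\len$ add up to at most $l$ does not exceed $\Phi(t)^ut^{-l}$.

Suppose that $X_0,\dots,X_{j-1}$ consist of $k$ wide and $m$ narrow patterns, and put
$d=|X_0|\cdots|X_{j-1}|$. An element of $G_0$ of length at most $n$ with respect to $A\cup B\cup T$ is the
image of some $w\in F$ with $\syl(w)\le n$ and $\len(w)\le n$. It is determined by the action of $w$ on
$X_0\times\dots\times X_{j-1}$ and by the $d$ sections of $w$ at this level. By Corollary~\ref{cor_levels},
these sections have at most $u=2^k\eta^mn+C$ syllables in total, and their values of $\len$ add up to at most
$2^kn$. Choosing first the number of syllables in each section and then the syllables, we obtain
\[
\gamma_{G_0}(n)\le d!\,(u+1)^d\,\Phi(t)^u\,t^{-2^kn}.
\]
Consequently,
\begin{equation}\label{eq_rate}
\limsup_{n\to\infty}\frac{\log\gamma_{G_0}(n)}{n}\le2^k\eta^m\log\Phi(t)+2^k\log(1/t),
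\end{equation}
whatever the patterns $X_j,X_{j+1},\dots$ are.

Now build the sequence inductively. Choose $t_k\in(0,1)$ with $2^k\log(1/t_k)\le1/k$. After the $k$-th wide
pattern, add narrow patterns until their total number $m$ satisfies $2^k\eta^m\log\Phi(t_k)\le1/k$, and then
add the next wide pattern. By \eqref{eq_rate}, the exponential growth rate of $G_0$ is at most $2/k$ for every
$k$. So it is zero.
\end{proof}

\begin{theor}\label{thm_amenable}
Every finitely generated amenable group embeds in a finitely generated amenable group with Property FW.
\end{theor}
\begin{proof}
By Lemma~\ref{lem_perfect} it is enough to embed a finitely generated perfect amenable group $H$. Use the
periodic sequence that defines $\mathcal G_8$. The group $G_0(H)$ contains $H$, and it has Property FW by
Theorem~\ref{thm_FW}.

The subgroup generated by $A$ and $B$ changes only the first coordinate of $\Omega_0\times H$, and it is
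isomorphic to $\mathcal G_8$. Let $R$ be the subgroup generated by the conjugates $gHg^{-1}$ with
$g\in\mathcal G_8$. Then $R$ is normal and $G_0(H)=R\,\mathcal G_8$.

Let $\Sigma\subset\Omega_0$ be the set of sequences consisting of $B$-ports. The element $ghg^{-1}$ multiplies
the $H$-coordinate by $h$ over the set $g\Sigma$, and it acts trivially elsewhere. Finitely many sets
$g\Sigma$ generate a finite partition of $\Omega_0$. So every finitely generated subgroup of $R$ embeds in a
finite direct power of $H$, and $R$ is amenable. The group $\mathcal G_8$ is amenable because it has
subexponential growth. Hence $G_0(H)$ is amenable.
\end{proof}

\section{Cut-points of the limit space}\label{sec_cut}

For bounded automata, ends of Schreier graphs correspond to local cut-points of the limit space \cite{BDN}.
In this section we check that the groups $\mathcal G_m$ have no local cut-points either.

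\subsection{Limit spaces and tiles}

Let $G$ be a finitely generated contracting self-replicating group over an alphabet $X$, with nucleus
$\nucl$. Its \emph{limit space} $\lims$ is a quotient of the space $X^{-\omega}$ of left-infinite sequences.
Two sequences $\dots x_2x_1$ and $\dots y_2y_1$ are identified if for every $n$ some element of $\nucl$ maps
$x_n\dots x_1$ to $y_n\dots y_1$. For $v\in X^n$, the \emph{tile} $\tile_v$ is the image of $X^{-\omega}v$ in
$\lims$. We use the following facts from \cite[Chapter~3]{Nek05}, which are also recalled in \cite{BDN} and
\cite{MNZ25}.
\begin{enumerate}
\item[(a)] The space $\lims$ is compact, metrizable and locally path-connected. The tiles of level $n$ form a
finite closed cover of $\lims$, and their diameters tend to zero uniformly as $n\to\infty$.
\item[(b)] Two tiles $\tile_u$ and $\tile_v$ of the same level intersect if and only if $u=g(v)$ for some
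$g\in\nucl$.
\item[(c)] Suppose that, for every $n$, the graph on $X^n$ with the edges $\{v,g(v)\}$, where $g\in\nucl$ and
$g|_v=1$, is connected. Then all tiles are connected.
\end{enumerate}
A point $\xi\in\lims$ is a \emph{local cut-point} if it has a connected open neighbourhood $U$ such that
$U\setminus\{\xi\}$ is disconnected.

\subsection{Absence of local cut-points}

\begin{theor}\label{thm_cutpoints}
For every $m\ge8$, the limit space of $\mathcal G_m$ has no local cut-points.
\end{theor}
\begin{proof}
Every element of $A\cup B$ is its own section at arbitrarily long words made of ports. So $\nucl$ contains
$A\cup B$ and generates the group. An element of $A\cup B$ that moves a word has trivial section at it, and
the group is transitive on every $X^n$. By (c), the tiles are connected.

Suppose that $U$ is a connected open neighbourhood of $\xi$ and that $U\setminus\{\xi\}$ is the disjoint union
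of nonempty open sets $U_1$ and $U_2$. The set $U$ is path-connected. So for $i=1,2$ there is a path
$\beta_i$ in $U_i\cup\{\xi\}$ from a point of $U_i$ to $\xi$.

Let $\Gamma_n$ be the Schreier graph on $X^n$ with respect to $\nucl$, and choose $v_n\in X^n$ with
$\xi\in\tile_{v_n}$. Fix $\rho\ge2$. By (a) and (b), for large $n$ all tiles $\tile_v$ with $v$ within
distance $\rho$ of $v_n$ lie in $U$ and avoid the starting points of $\beta_1$ and $\beta_2$. Give such a
vertex $v$ the colour $0$ if $\xi\in\tile_v$. Otherwise the connected set $\tile_v$ lies in $U_1$ or in $U_2$,
and we give $v$ the colour $1$ or $2$ accordingly. By (b), every vertex of colour $0$ is within distance $1$
of $v_n$, and no edge joins the colours $1$ and $2$.

The vertices whose tiles meet $\beta_i$ span a connected subgraph of $\Gamma_n$. This subgraph contains $v_n$
and a vertex at distance greater than $\rho$ from $v_n$. Hence there is a vertex of colour $i$ at each of the
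distances $2,\dots,\rho$ from $v_n$.

Pass to a subsequence along which the labelled and coloured balls around $v_n$ stabilize for every radius.
The limit is the Schreier graph of a transitive action of $\mathcal G_m$. In it, the colour $0$ occurs
finitely often, the colours $1$ and $2$ occur infinitely often, and no edge joins the colours $1$ and $2$. So
the vertices of colour $1$ form a splitting set. This contradicts Theorem~\ref{thm_example}.
\end{proof}

\section{Examples}\label{sec_examples}

\subsection{Explicit exponents}

The group $\mathcal G_8$ acts on an alphabet of $d=8\cdot95^8$ letters, and $\theta=2(10/11)^8$. We have
$\log d<38.52$ and $\log(1/\theta)>0.069$, so Lemma~\ref{lem_growth} applies with $\alpha=0.999$. As
$m\to\infty$, the threshold in Lemma~\ref{lem_growth} for $\mathcal G_m$ tends to
\[
\frac{\log95}{\log(95/\eta)}<0.98.
\]
We have made no attempt to optimize the patterns.

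A nontrivial element of $A\cup B$ has exactly $2^n$ nontrivial sections at the words of $X^n$. So the
automaton generating $\mathcal G_m$ has exponential activity. In particular it is not bounded.

\subsection{Only narrow patterns}

The wide patterns cannot be omitted. Let $X_i=\Nr$ for all $i$, and let $H=1$. Then $G_0$ is generated by a
bounded automaton. The proof of Theorem~\ref{thm_example}, with $\theta=\eta$, shows that it is a torsion
group of intermediate growth. We exhibit a Schreier graph of $G_0$ with more than one end.

Let $y=y_1$ be the common point of $U_1$ and $V_1$, and let $\xi=yyy\dots$. The orbit of $\xi$ consists of the
sequences that differ from $\xi$ in finitely many places. Put $\epsilon(x)=0$ for $x\in U_1\setminus\{y\}$,
and $\epsilon(x)=1$ for $x\notin U_1$. Colour a point $x_0x_1\ldots\ne\xi$ of the orbit by
$\epsilon(x_j)+j\pmod2$, where $j$ is the last index with $x_j\ne y$.

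A generator changes at most one letter. Away from $\xi$, it could alter the colour only by exchanging $y$ with
another letter at a position $j\ge1$ that is followed by $yy\dots$. There are two cases.
\begin{itemize}
\item If the generator has type $A$, the preceding letter is $z_{11}$, with $\epsilon=1$, and the other letter
has $\epsilon=0$.
\item If it has type $B$, the preceding letter is $z_0$, with $\epsilon=0$, and the other letter has
$\epsilon=1$.
\end{itemize}
In both cases the colour is preserved. Both colour classes are infinite, so removing $\xi$ leaves at least two
infinite components.

\subsection{A group containing all groups of polynomial growth}

There are only countably many finitely generated virtually nilpotent groups up to isomorphism. Let $\Gamma$ be
the direct sum of all of them and of $\mathbb Q$. Every finitely generated subgroup of $\Gamma$ has polynomial
growth. By Theorem~\ref{thm_embedding}, there is a single finitely generated group of intermediate growth that
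contains $\mathbb Q$ and every finitely generated group of polynomial growth, and all of whose infinite
Schreier graphs have exactly one end.

\end{document}
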